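\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcounter{zlist}
\newenvironment{zlist}{\begin{list}{{\rm(\arabic{zlist})}}{
\usecounter{zlist}\leftmargin2.5em\labelwidth2em\labelsep0.5em
\topsep0.6ex\itemsep0.3ex}}{\end{list}}
\newcounter{blist}
\newenvironment{blist}{\begin{list}{{\rm(\alph{blist})}}{
\usecounter{blist}\leftmargin2.5em\labelwidth2em\labelsep0.5em
\topsep0.6ex\itemsep0.3ex}}{\end{list}}
\newcounter{rlist}
\newenvironment{rlist}{\begin{list}{{\rm(\roman{rlist})}}{
\usecounter{rlist}\leftmargin2.5em\labelwidth2em\labelsep0.5em
\topsep0.6ex\itemsep0.3ex}}{\end{list}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thm}[theorem]{}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
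\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\ot}{\otimes}
\newcommand{\act}{\triangleright}
\newcommand{\fin}{{\rm fin}}
\newcommand{\wM}{\widetilde{M}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Outer actions of compact Lie groups and Galois extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite group of outer automorphisms of a simple ring gives rise to a
{\em Galois extension}. We prove the corresponding statement for compact Lie
groups with semisimple identity component acting on arbitrary factors with
separable predual. Every outer action is {\em minimal}, and hence its finite
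vectors form a faithfully flat Hopf-Galois extension of the fixed algebra. For a
general compact Lie group the only obstruction lies in the central torus of the
identity component. The main tool is the Miyashita-Ulbrich action on the
relative commutant of the fixed algebra. In the final section we classify, up to
conjugacy, all actions of compact connected semisimple Lie groups on the
hyperfinite ${\rm II}_1$ factor. In particular, a simple group with trivial
centre has exactly one action on this factor which is not inner.
\smallskip

Key Words: Galois extensions, Miyashita-Ulbrich action, outer actions, minimal
actions, compact Lie groups, hyperfinite factor.

AMS classification: 46L55, 46L40, 16T15.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $B$ be a comodule algebra over a Hopf algebra $H$, with coinvariants $N$.
The extension $N\subset B$ is {\em Galois} if the canonical map
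$B\ot_NB\to B\ot H$ is bijective. Mesablishvili and Wisbauer \cite{MW} treat
this notion for entwined monads and comonads. Their comparison functor is an
equivalence exactly when a Galois condition and a descent condition hold, and
their last section exhibits cases in which the second need not be assumed. We ask
the same about the first: which actions are automatically Galois? For a finite
group acting on a simple ring, a classical sufficient condition is that the
action be {\em outer}, that is, that only the neutral element acts by an inner
automorphism (see \cite{Mi}).

We answer the question for the Hopf algebra $\cO(K)$ of a compact Lie group $K$
acting on a von Neumann factor $M$. Here one aims at a property stronger than the
Galois condition. An action is {\em minimal} if it is faithful and
$(M^K)'\cap M=\C$. Minimal actions have a Galois correspondence
(Izumi, Longo and Popa \cite{ILP}), and on the hyperfinite ${\rm II}_1$ factor
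$R$ they are unique up to conjugacy (Masuda and Tomatsu \cite{MT}). They are
always outer. The converse is known for finite groups, for full factors
(Marrakchi and Vaes \cite{MV}), and under a spectral gap assumption (Morando
\cite{Mo}). The last two results do not apply to $R$, where every automorphism
is approximately inner. In fact, on $R$ the converse fails for the circle and for
some profinite groups (see \ref{examples}). For simple Lie groups it includes the
question from \cite{HLS} whether such a group can act ergodically on $R$, which
Wassermann \cite{Wa3} answered for $SU(2)$ (see also \cite{NT}).

In Section 1 we set up the Miyashita-Ulbrich action of $\cO(K)$ on the relative
commutant $(M^K)'\cap M$. This algebra is a direct integral of ergodic actions,
and Section 2 supplies what we need to know about these. In Section 3 this
information is carried back to $M$. For connected $K$ we obtain (Theorem
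\ref{main})
$$(M^K)'\cap M=(M^D)'\cap M,$$
where $D$ is generated by the centre of $K$ and the simple normal subgroups which
act by inner automorphisms.

Section 4 contains our main result (Theorem \ref{minimal}): {\em an action of a
compact Lie group $K$ on a factor $M$ is minimal if and only if it is outer and
$M^S$ is a factor, where $S$ is the central torus of the identity component
$K^0$.} Thus, if $K^0$ is semisimple, every outer action is minimal and gives a
faithfully flat Galois extension. No assumption on the type of $M$ is made.

In the final section we classify all actions of compact connected semisimple Lie
groups on $R$ (Theorem \ref{classification}). {\em For a simply connected group,
complete invariants are the normal subgroup acting by inner automorphisms and a
probability measure on its dual, taken up to translation by characters.} This is
the counterpart of the classifications by Jones \cite{Jo} for finite groups and
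by Jones and Takesaki \cite{JT} for compact abelian groups.

\section{Cleft actions}

All von Neumann algebras are assumed to have separable predual, and all actions
to be continuous. By $K$ we denote a compact Lie group with neutral element $e$
and Lie algebra $\fk$. Unless said otherwise, a representation $\pi$ of $K$ is
unitary and acts on some $V=\C^d$. Its coefficients $\pi_{ij}$ and its character
$\chi_\pi$ lie in the commutative Hopf algebra $\cO(K)$ of representative
functions.

For an action $\alpha$ on $M$, let $M^\fin$ be the dense subalgebra of $K$-finite
elements and $\partial_X$ the derivation of $M^\fin$ given by $X\in\fk$. A
subgroup has {\em finite spectrum} on $M$ if only finitely many of its irreducible
representations occur in $M$. We use two standard facts on corners. For a von
Neumann subalgebra $N\subset M$ and a projection $p\in N$,
\begin{equation}\label{corner}
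(pNp)'\cap pMp=(N'\cap M)p .
\end{equation}
Moreover, an automorphism of a factor which is inner on a nonzero invariant corner
is inner.

\begin{thm}\label{cleft}{\bf Multiplets and eigenmatrices.} \em
Put $N=M^K$. A {\em $\pi$-multiplet} is a column $\xi=(\xi_i)\in V\ot M$ with
$\alpha_g(\xi)=\pi(g)^{-1}\xi$ for all $g\in K$. The entries of all multiplets
span $M^\fin$. For $\pi$-multiplets $\xi,\eta$, the sums
$\xi^*\eta=\sum_i\xi_i^*\eta_i$ and $\sum_i\xi_i\eta_i^*$ lie in $N$, and
$\overline\xi=(\xi_i^*)$ is a $\overline\pi$-multiplet.

An {\em eigenmatrix} for $\pi$ is a unitary $w\in\End(V)\ot M$ whose columns are
$\pi$-multiplets. We call the action {\em cleft} if every $\pi$ has an
eigenmatrix. Then every $\pi$-multiplet is of the form $wy$ with $y\in V\ot N$.
Taking adjoints, we see that $M^\fin$ is spanned by the elements $nw_{ij}^*$,
where $n\in N$ and $w$ runs through the eigenmatrices. Note that $\Ad w$
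intertwines $\id\ot\alpha$ with the action $\alpha^\pi=\Ad\pi\ot\alpha$.

The {\em stabilisation} of an action is $\wM=M\,\overline\ot\,B(L^2K)$ with the
action $\alpha\ot\Ad\lambda$, where $\lambda$ is the left regular representation.
It is cleft for every closed subgroup $L\subset K$. Indeed, choose a Borel map
$s:K\to L$ with $s(lx)=l\,s(x)$ and take $w=\pi\circ s\in\End(V)\ot L^\infty(K)$.
The given action is the corner of $\wM$ cut out by the projection onto the
constant functions. The same elements of $K$ are inner on $M$ and on $\wM$.
\end{thm}

\begin{thm}\label{MU}{\bf The Miyashita-Ulbrich action.} \em
Let $\alpha$ be cleft and put $Z=N'\cap M$. The following is the usual action on
the centraliser of the coinvariants in a Galois extension (see \cite{DT}). For
$z\in Z$ and an eigenmatrix $w$ for $\pi$, put
$$\beta_\pi(z)=w(1\ot z)w^* .$$
This is the only matrix over $M$ with $\beta_\pi(z)\xi=\xi z$ for all
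$\pi$-multiplets $\xi$. Since $n\xi$ is a multiplet for $n\in N$, its entries lie
in $Z$. Intertwiners take multiplets to multiplets, so $\beta_\pi(z)$ is natural
in $\pi$. Hence there is a bilinear map $\act:\cO(K)\times Z\to Z$ with
$\beta_\pi(z)_{ij}=\pi_{ij}\act z$, and
\begin{equation}\label{rule}
\xi_i\,z=\sum_j(\pi_{ij}\act z)\,\xi_j .
\end{equation}
\end{thm}

\begin{proposition}\label{MU.prop} With the notation above,
\begin{zlist}
\item $Z$ is an $\cO(K)$-module;
\item $\beta_\pi\alpha_g=\alpha^\pi_g\beta_\pi$, that is,
$\alpha_g(f\act z)=f^g\act\alpha_g(z)$, where $f^g(x)=f(g^{-1}xg)$;
\item $\beta_\pi(Z)$ commutes with the fixed points of $\alpha^\pi$;
\item for $g\in K$ and $z\in M$, one has $xz=z\alpha_g^{-1}(x)$ for all $x\in M$
if and only if $z\in Z$ and $f\act z=f(g)z$ for all $f\in\cO(K)$.
\end{zlist}
\end{proposition}

\begin{proof}
If $w,w'$ are eigenmatrices for $\pi,\rho$, then $(w_{ij}w'_{kl})$ is one for
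$\pi\ot\rho$. Applying (\ref{rule}) twice gives
$(\pi_{ij}\rho_{kl})\act z=\pi_{ij}\act(\rho_{kl}\act z)$, which is (1).
Assertions (2) and (3) hold because $\Ad w$ intertwines $\id\ot\alpha$ and
$\alpha^\pi$. Both conditions in (4) say that $w(1\ot z)=(\pi(g)\ot z)w$ for all
eigenmatrices $w$, and that $z$ commutes with $N$.
\end{proof}

\begin{thm}\label{neutral}{\bf Neutral representations.} \em
Call $\pi$ {\em neutral} if $\beta_\pi(z)=1\ot z$ for all $z\in Z$. Equivalently,
$Z$ commutes with the entries of all $\pi$-multiplets. This property passes to
sums, tensor products and subrepresentations.

Suppose that a family of neutral representations is closed under conjugation and
has common kernel $L$. By the Peter-Weyl theorem every representation of $K/L$ is
then neutral, and therefore $Z=(M^L)'\cap M$.
\end{thm}

The next lemma is a variant of Dedekind's independence of characters. It depends
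on the commutativity of $\cO(K)$.

\begin{lemma}\label{Dedekind}
Let $\alpha$ be a cleft action on a factor $M$, and let $L$ be the kernel of the
action of $K$ on the centre of $Z$. Then every representation of $K/L$ is neutral.
\end{lemma}

\begin{proof}
By \ref{neutral} it suffices to consider an irreducible $\pi$ having a nonzero
multiplet $\xi$ with entries in the centre of $Z$. Put
$y_{ij}(z)=\pi_{ij}\act z-\delta_{ij}z$ and
$$\mathcal R=\Big\{\eta\in V\ot M\ \Big|\ \sum_jy_{ij}(z)\eta_j=0
\text{ for all $i$ and all } z\in Z\Big\}.$$
This is a weakly closed right $M$-submodule. It contains $\xi$ by (\ref{rule}),
and it is stable under left multiplication by $N$.

Let $w$ be an eigenmatrix for some $\rho$. From $(1\ot z)w^*=w^*\beta_\rho(z)$ and
$\rho_{lk}\act y_{ij}(z)=y_{ij}(\rho_{lk}\act z)$ we get, for $\eta\in\mathcal R$,
$$\sum_jy_{ij}(z)\,(w^*)_{ak}\,\eta_j
=\sum_l(w^*)_{al}\sum_jy_{ij}(\rho_{lk}\act z)\,\eta_j=0 .$$
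Thus $\mathcal R$ is stable under left multiplication by $M^\fin$, and so it is an
$M$-subbimodule. Since $M$ is a factor, $\mathcal R=V_0\ot M$ for a subspace
$V_0\subset V$. The entries of $\xi$ are linearly independent, so $V_0=V$. This
means that $y_{ij}(z)=0$.
\end{proof}

\section{Ergodic actions}

An action is {\em ergodic} if its fixed algebra is $\C$. By \cite{HLS}, the
invariant state $\tau$ is then a trace, and each irreducible representation
occurs with finite multiplicity. The aim of this section is Theorem \ref{ergodic}.

\begin{thm}\label{Cohen}{\bf Measures with integral Fourier transform.} \em
For a coset $C$ of a closed subgroup of a compact abelian group, let $m_C$ be the
translate to $C$ of the Haar probability measure. We use Cohen's idempotent
theorem (\cite{Co}, \cite[Chapter 3]{Ru}) in the following form.
\smallskip

{\em If the Fourier transform of a complex measure $\omega$ has values in
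$\frac1n\Z$, then $\omega$ is a finite linear combination of measures
$\gamma\, m_L$, with $\gamma$ a character and $L$ a closed subgroup.}
\smallskip

The theorem is usually stated for the values $0,1$. The general case follows,
since the transform has finitely many level sets and their indicator functions
are polynomials in it. We note two consequences.
\begin{zlist}
\item On a torus, $\omega=\sum_Cq_Cm_C$, where $C$ runs through finitely many
distinct cosets of subtori and each $q_C$ is a trigonometric polynomial which does
not vanish identically on $C$. These $m_C$ are mutually singular.
\item If $\omega$ is positive and nonzero, then $m_C\ll\omega$ for some coset $C$.
\end{zlist}
The first is clear. For (2), collect the subgroups $L$ into commensurability
classes. Different classes contribute mutually singular measures. The contribution
of one class lives on finitely many cosets $C$ of the intersection of its members,
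and there it has the form $q\,m_C$ with a trigonometric polynomial $q$. Choose a
class and a coset with $q|_C\ne0$. Up to translation, $q|_C$ factors through a
compact Lie quotient. After shrinking $C$ to the preimage of a suitable connected
component, $q$ is nonzero almost everywhere, by analyticity.
\end{thm}

\begin{thm}\label{setting}{\bf The simple corners.} \em
From here up to \ref{finite}, $K$ is connected and acts ergodically on a factor
$P$. Let $M=\widetilde P$, let $N$ and $Z$ be as in \ref{MU}, and let $\Tr$ be the
product of $\tau$ with the operator trace.

The isotypic projections of $\lambda$ have finite rank and cut out finite
dimensional corners of $N$. Hence $N$ is a product of type I factors $Nc_m$,
$m\in I$, with central projections $c_m$. Choose minimal projections
$p_m\in Nc_m$, each lying under an isotypic projection of $\lambda$, and put
$d_m=\Tr(p_m)$. We take one of them, $p_o$, to be the projection onto the
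constants, so that $p_oMp_o=P$ and $d_o=1$. The map $z\mapsto zp_m$ is an
equivariant isomorphism $Zc_m\to p_mMp_m$, whose inverse we write as
$x\mapsto\widehat x$.

Let $\cE_\pi(n,m)$ be the space of $\pi$-multiplets with entries in $p_nMp_m$. It
is a Hilbert space by $v^*v'=\langle v,v'\rangle p_m$, of finite dimension
$A_\pi(n,m)$. Since $M$ is a factor, for any $n,m$ it is nonzero for some $\pi$.
Below, $\sum_{v}$ denotes summation over an orthonormal basis of $\cE_\pi(n,m)$.

For an eigenmatrix $w$, the projection $w^*(1\ot p_n)w$ cuts out a finite
dimensional corner of $\End(V)\ot N$, so it is a finite sum of minimal projections.
This gives the finite sum $1\ot p_n=\sum_m\sum_v vv^*$. Taking traces,
respectively using (\ref{rule}), we obtain
\begin{equation}\label{dim}
\sum_mA_\pi(n,m)\,d_m=d_n\dim\pi,
\end{equation}
\begin{equation}\label{local}
(\pi_{ij}\act z)\,p_n=\sum_m\sum_v v_i\,z\,v_j^* .
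\end{equation}
For $v,v'\in\cE_\pi(n,m)$ the trace property yields
\begin{equation}\label{bar}
\sum_iv_iv_i'^*=\frac{d_m}{d_n}\,\langle v',v\rangle\,p_n .
\end{equation}
Thus $v\mapsto(d_n/d_m)^{1/2}\,\overline v$ is an antiunitary map onto
$\cE_{\overline\pi}(m,n)$.

Let $\cB=\bigoplus_m(Zc_m)^\fin$ (algebraic direct sum), and let $\cH$ be its
completion for the $K$-invariant inner product
$$\langle y,z\rangle=\sum_md_m\Tr(p_m\,y^*z).$$
The set $I$ labels the simple objects of the module category attached to $P$ (see
\cite{DY}), and $\cH$ is its annular representation (compare \cite{Jo2}).
\end{thm}

\begin{proposition}\label{H.prop}
The subspace $\cB\subset Z$ is an $\cO(K)$-submodule, and
\begin{zlist}
\item the action $\act$ extends to a $*$-representation of $C(K)$ on $\cH$;
\item the $\delta_m=c_m/d_m$ form an orthonormal basis of $\cB^K$, with
$\chi_\pi\act\delta_m=\sum_nA_\pi(n,m)\delta_n$;
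\item for $\xi\in\cE_\pi(o,o)$ and $y\in P$, one has
$\sum_j\pi_{ij}\act\widehat{y\xi_j}=\widehat{\xi_iy}$;
\item if $I$ is finite, then the trace $\Theta(\pi,\rho)$ of $\chi_\rho\act-$ on
the finite dimensional space $(V_\pi\ot\cH)^K$ satisfies
$\Theta(\rho,\pi)=\overline{\Theta(\pi,\rho)}$.
\end{zlist}
\end{proposition}

\begin{proof}
For fixed $m$, only finitely many $A_\pi(n,m)=A_{\overline\pi}(m,n)$ are nonzero.
So $\cB$ is a submodule by (\ref{local}) and \ref{MU.prop}(2).

(1) For $z\in Zc_m$ and $y\in Zc_n$, formulas (\ref{local}) and (\ref{bar}) give
$$\langle y,\pi_{ij}\act z\rangle=d_n\sum_v\Tr(y^*v_izv_j^*)
=\langle\overline{\pi_{ij}}\act y,z\rangle .$$
The operators are bounded since $\sum_j|\pi_{ij}|^2=1$. The representation extends
to $C(K)$ because all $*$-characters of $\cO(K)$ are evaluations at points of $K$.

(2) This is immediate from (\ref{local}) and (\ref{bar}).

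(3) By (\ref{local}), the left hand side times $p_n$ is
$\sum_vv_i\,y\,\big(\sum_j\xi_jv_j^*\big)$, with $v$ in a basis of $\cE_\pi(n,o)$.
The inner sum lies in $p_oNp_n$. It vanishes for $n\neq o$, and for $n=o$ it
equals $\langle v,\xi\rangle p_o$ by (\ref{bar}).

(4) The columns $\widehat v/d_m$, for $v$ in orthonormal bases of the
$\cE_\pi(m,m)$, form an orthonormal basis of $(V_\pi\ot\cH)^K$. Hence
$$\Theta(\pi,\rho)=\sum_m\frac1{d_m}\sum_{v,v'}\sum_{i,k}
\Tr\big(v_i^*\,v'_k\,v_i\,v_k'^*\big),$$
where $v'$ runs through an orthonormal basis of $\cE_\rho(m,m)$. Complex
conjugation and the trace property exchange the roles of $v$ and $v'$.
\end{proof}

Let $T$ be a maximal torus, $W$ the Weyl group and $\Lambda$ the character group of
$T$. For $a\in\Lambda$, the function $s_a(t)=\sum_{w\in W}(wt)^a$ is the
restriction of a virtual character of $K$. Let $\nu_m$ be the $W$-invariant measure
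on $T$ with
$$\int_Tf\,d\nu_m=\langle\delta_o,f\act\delta_m\rangle
\quad\text{for all class functions } f .$$
By \ref{H.prop}(2), its Fourier coefficients lie in $\frac1{|W|}\Z$, so that
\ref{Cohen}(1) applies. In particular, the probability measure $\nu=\nu_o$ has the
form $\sum_Cq_Cm_C$ with $q_C\geq0$ on $C$.

\begin{lemma}\label{subtorus}
If $I$ is infinite, one of the cosets $C$ occurring in $\nu$ is a subtorus of
positive dimension.
\end{lemma}

\begin{proof}
Suppose not. Then $e$ is not an accumulation point of the support of $\nu$. Choose
a faithful self-conjugate $\pi$ containing so many copies of the trivial
representation that $\phi=\chi_\pi/\dim\pi$ has values in $[0,1]$. There is a
$\theta<1$ with $\phi\le\theta$ on ${\rm supp}\,\nu\setminus\{e\}$. Let $\zeta$ be
the component of $\delta_o$ in the spectral subspace of $\{e\}$. Then
\begin{equation}\label{gap}
\|\phi^r\act\delta_o-\zeta\|\le\theta^r .
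\end{equation}
We regard these vectors as nonnegative functions on $I$. The supports $I_r$ of
$\phi^r\act\delta_o$ are finite, increase with $r$, and exhaust $I$.

Let $b(r)$ be the sum of the dimensions of the inequivalent irreducible
constituents of $\pi^{\ot r}$. By Weyl's dimension formula, it is bounded by a
polynomial in $r$. From (\ref{dim}) we get
$$\sum_{m\in I_r}d_m\le b(r)\quad\text{and}\quad
\sum_m(\phi^r\act\delta_o)(m)\,d_m=1 .$$
Together with (\ref{gap}), this shows that $\zeta\neq0$. So
$\zeta(o)=\|\zeta\|^2>0$.

For $m\in I_{r+1}$ there is an irreducible $\rho\subset\pi^{\ot(r+1)}$ with
$A_\rho(m,o)>0$. Since $\chi_\rho\act\zeta=(\dim\rho)\zeta$, it follows that
$\zeta(m)\geq\zeta(o)/b(r+1)$. If $m\notin I_r$, then also $\zeta(m)\le\theta^r$ by
(\ref{gap}). These two estimates are incompatible for large $r$. Hence the $I_r$
stabilise and $I$ is finite.
\end{proof}

Call $X\in\fk$ {\em inner} if $\partial_X=[h,-]$ for some $h\in P^\fin$. This
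includes the case $\partial_X=0$.

\begin{proposition}\label{infinite}
If $I$ is infinite, then some nonzero $X\in\fk$ is inner.
\end{proposition}

\begin{proof}
Let $T_1$ be a subtorus as in Lemma \ref{subtorus}, $q=q_{T_1}$, and $L$ the
centraliser of $T_1$ in $K$.
\smallskip

(1) {\em A map $\Psi:\cB\to L^2(T_1)$.} The spectral measure $\mu$ of $\delta_o$ on
$K$ is invariant under conjugation, so it is the image of $dg\ot\nu$ under
$(g,t)\mapsto gtg^{-1}$. The orthogonal projection
$$\Pi:\cH\to\overline{C(K)\act\delta_o}\simeq L^2(K,\mu)$$
commutes with $C(K)$ and with $K$. Since $\nu\geq q\,m_{T_1}$, the formula
$$(jF)(g,t)=q(t)F(gtg^{-1})$$
defines a bounded map $j:L^2(K,\mu)\to L^2(K\times T_1)$. For $z\in\cB$, the left
translates of $g\mapsto(j\Pi z)(g,-)\in L^2(T_1)$ span a finite dimensional space,
so this function is continuous. Let $\Psi(z)$ be its value at $e$. Then
$$\Psi(f\act z)=f|_{T_1}\Psi(z),\qquad
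\Psi(\alpha_lz)=\Psi(z)\ \text{ for } l\in L,\qquad\Psi(\delta_o)=q .$$

(2) {\em $\Psi$ has values in $\cO(T_1)$.} The class function $F_m=\Pi\delta_m$
satisfies $\nu_m=F_m\nu$. The part of $\nu_m$ which is absolutely continuous with
respect to $m_{T_1}$ is therefore $\Psi(\delta_m)\,m_{T_1}$. By \ref{Cohen}(1),
$\Psi(\cB^K)\subset\cO(T_1)$.

Let $U\subset\cB$ be a finite dimensional $K$-submodule. By $L$-invariance it
suffices to consider $z\in U^L$. If $h=\sum f_i\ot z_i\in\cO(K)\ot U$ is
{\em covariant}, that is, $h(gxg^{-1})=\alpha_g(h(x))$, then
$\sum f_i\act z_i\in\cB^K$. Hence
\begin{equation}\label{covariant}
\sum_if_i|_{T_1}\,\Psi(z_i)\in\cO(T_1).
\end{equation}
Put $\Delta=\prod_{i\ne j}(1-\gamma_i\gamma_j^{-1})$, where the $\gamma_i$ are the
distinct weights of $T_1$ in a faithful representation of $K$. If
$t\in(T_1)_\C$ and $\Delta(t)\neq0$, the eigenspaces of $t$ are the weight spaces,
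so the centraliser of $t$ in $K_\C$ is $L_\C$. The class of $t$ is closed in
$K_\C$. Every element of $U^L$ defines a regular equivariant map from this class
to $U$. Extending this map to $K_\C$ and averaging over $K$, we see that the values
$h(t)$ of covariants fill $U^L$.

Thus the quotient of $\cO(T_1)\ot U^L$ by the $\cO(T_1)$-span of the restricted
covariants is supported in the zero set of $\Delta$. By the Nullstellensatz it is
killed by some power $\Delta^r$. Now (\ref{covariant}) gives
$\Delta^r\Psi(z)\in\cO(T_1)$.

Suppose that $\psi\in L^2(T_1)$ and $(1-\gamma)\psi\in\cO(T_1)$ for a character
$\gamma\neq1$. Then the Fourier coefficients of $\psi$ are invariant under the
shift by $\gamma$, with finitely many exceptions. They are square summable and
$\gamma$ has infinite order, so $\psi\in\cO(T_1)$. Removing the factors of
$\Delta^r$ one at a time, we obtain $\Psi(z)\in\cO(T_1)$.
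\smallskip

(3) {\em Twisted traces.} For $t\in T_1$ and $x\in P^\fin$, put
$\tau_t(x)=\Psi(\widehat x)(t)$. Then $\tau_t(1)=q(t)$, and \ref{H.prop}(3) gives
$$\tau_t(xy)=\tau_t\big(y\,\alpha_t^{-1}(x)\big).$$
Choose $X\neq0$ in the Lie algebra of $T_1$ such that $q(\exp sX)$ is not
identically zero. Expand $\tau_{\exp sX}=s^k(\ell_0+s\ell_1+\cdots)$ with
$\ell_0\neq0$. Then
$$\ell_0([x,y])=0,\qquad\ell_1([x,y])=-\ell_0(y\,\partial_Xx).$$
Each isotypic component of $\ell_0$ is again a trace. It has the form $\tau(h\,-)$
with $h\in P^\fin$, and $h$ is then central. As $P$ is a factor, $\ell_0=c\tau$ with
$c\neq0$.

Let $Q=\int\phi(g)\alpha_g\,dg$ be the projection onto the isotypic components of
$P$ belonging to the constituents of the self-dual representation $\fk_\C$. It has
finite rank, so $\ell_1Q=\tau(h\,-)$ for some $h\in P^\fin$. Integrate
$$\ell_1(\alpha_g[x,y])=-c\,\tau\big(y\,\partial_{\Ad(g^{-1})X}\,x\big)$$
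against $\phi$. This yields $\tau([h,x]y)=-c\,\tau((\partial_Xx)y)$ for all $x,y$,
that is, $\partial_X=[-h/c,-]$.
\end{proof}

The symmetry \ref{H.prop}(4) is an analogue of modular invariance. We use it much as
modular invariance is used to bound quantum subgroups at finite level (see
\cite{Ga}), here in combination with Cohen's theorem.

\begin{proposition}\label{finite}
Let $K$ be the product of a simply connected group and a torus. If $I$ is finite,
then $K$ is abelian.
\end{proposition}

\begin{proof}
Let $D(t)=\prod(1-t^{r})=\sum_cD_c\,t^c$, the product being taken over all roots
$r$. Then $D\geq0$ and $D_c=D_{-c}\in\Z$. By the assumption on $K$, each element of
the dense set $T_{\rm reg}=\{D>0\}$ has centraliser $T$.

For $t\in T$, let $\cH_t\subset\cH$ be the spectral subspace of the conjugacy class
of $t$. Put $n(t,\pi)=\dim(V_\pi\ot\cH_t)^K$, and extend $n$ and $\Theta$ additively
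to virtual characters. Define the integers
$$\sigma(t,a)=|W_t|\,n(t,s_a),\qquad t\in T,\ a\in\Lambda,$$
where $W_t$ is the stabiliser of $t$. For fixed $a$, almost all of them vanish, and
$\Theta(s_a,s_b)=\sum_t\sigma(t,a)t^b$. We have three facts.
\begin{rlist}
\item $\sum_t\sigma(t,a)\,t^b=\sum_t\sigma(t,b)\,t^{-a}$, by \ref{H.prop}(4).
\item $\sigma(t,a)\geq0$ for $t\in T_{\rm reg}$. Indeed, by the imprimitivity
theorem $\cH_t$ is induced from a representation of $T$. By Frobenius reciprocity,
$n(t,s_a)$ is the sum of the multiplicities of the weights $-wa$ in it.
\item $\sigma(e,a)=|W|\int_Tt^aD(t)\,dt$. Indeed, since $I$ is finite, $\cB$
consists of all finite vectors of $\cH$. By \ref{MU.prop}(4), those in $\cH_e$ are
central in $M$. So $\cH_e=\C1$, and Weyl's integration formula applies.
\end{rlist}
Put $\kappa(s,a)=\sum_cD_c\,\sigma(s,a+c)\in\Z$. For $b\in\Lambda$, let $\omega_b$ be
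the measure on $T$ with mass $D(t)\sigma(t,b)$ at each point $t$. It is positive by
(ii), and by (i)
$$\int t^{-a}\,d\omega_b(t)=\sum_s\kappa(s,a)\,s^b .$$
Let $\Gamma$ be the compact dual of the countable group generated by those $s$ for
which some $\kappa(s,a)\neq0$. The image of $\Lambda$ in $\Gamma$ is dense. By
Bochner's theorem, the $\omega_b$ therefore extend to a weakly continuous family of
positive measures $\omega_x$, $x\in\Gamma$, with
$$\int t^{-a}\,d\omega_x(t)=\sum_s\kappa(s,a)\,x(s).$$

For every open set $O\subset T_{\rm reg}$ we claim that
\begin{equation}\label{atom}
\omega_x(O)>0\quad\text{implies}\quad\int_OD^{-1}\,d\omega_x\geq1 .
\end{equation}
Choose $f\in C_c(O)$ with $0\le f\le1$ and $f=1$ near a point of the support of
$\omega_x$. For $b$ close to $x$, the measure $\omega_b$ has an atom where $f=1$. As
$\sigma$ is integral, $\int fD^{-1}d\omega_b\geq1$. Passing to the limit proves the
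claim.

Consider the measure $\omega=d\omega_x(t)\,dx$ on $T\times\Gamma$. Its Fourier
coefficients are the integers $\kappa(s,a)$. Its marginal on $\Gamma$ is absolutely
continuous, and by (iii) its marginal on $T$ is $|W|D^2dt$. By \ref{Cohen}(2), there
is a coset $C$ with $m_C\ll\omega$. Both marginals of $m_C$ are then absolutely
continuous Haar measures of cosets. So the one on $T$ is $dt$, and the one on
$\Gamma$ is at most $k\,dx$ for some integer $k$.

Let $O\subset T_{\rm reg}$ be open and let $Y=\{x\mid\omega_x(O)>0\}$, an open subset
of $\Gamma$. The set $O\times(\Gamma\setminus Y)$ is null for $\omega$, hence for
$m_C$. Using (\ref{atom}), we get
$$\int_Odt=m_C(O\times Y)\le k\int_Ydx
\le k\int_\Gamma\int_OD^{-1}d\omega_x\,dx=k\,|W|\int_OD\,dt .$$
Thus $D\geq1/(k|W|)$ on $T_{\rm reg}$, and by continuity on $T$. Therefore
$D(e)\neq0$, which means that there are no roots.
\end{proof}

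\begin{theorem}\label{ergodic}
If a compact Lie group $K$ acts ergodically on a factor $P$, then $[K^0,K^0]$ has
finite spectrum on $P$.
\end{theorem}

\begin{proof}
First let $K$ be connected. The inner elements form an ideal $\fn\subset\fk$. For
$X\in\fn$, let $h_X$ be the unique element with $\partial_X=[h_X,-]$ and
$\tau(h_X)=0$. Then $X\mapsto h_X$ is an equivariant Lie homomorphism into the
skew-adjoint elements of $P$. If $X$ is central, then $h_X$ is fixed and hence zero.

Passing to a finite cover, write $K=K_1\times K_2$, where $K_1$ is simply connected
with Lie algebra $[\fn,\fn]$. Then $h$ integrates to a unitary representation of
$K_1$ in $P$, which implements the action of $K_1$ and is fixed by $K_2$. Its
isotypic projections are fixed by $K$, so there is only one. Thus
$P=\End(V)\ot P_2$, where $K_1$ acts only on the first factor, and $K_2$ acts only on
the second, and ergodically.

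An element of $\fk_2$ which is inner on $P_2$ is inner on $P$. It therefore lies in
the centre of $\fn$ and acts trivially. So the image of $K_2$ in the automorphism
group of $P_2$ has no nonzero inner element in its Lie algebra. By Propositions
\ref{infinite} and \ref{finite}, applied to a suitable finite cover, this image is
abelian. Hence $[K,K]$ acts trivially on $P_2$ and has finite spectrum on $P$.

In general, $P^{K^0}$ carries an ergodic action of a finite group and so is finite
dimensional. Write $1=\sum p_i$ with minimal projections of $P^{K^0}$. The connected
case applies to each factor $p_jPp_j$. Since $p_iPp_j\neq0$, it contains a nonzero
$K^0$-multiplet $v$, which we can scale so that $\sum_av_av_a^*=p_i$. Then
$p_iPp_j=\sum_av_a\,p_jPp_j$, and this has finite spectrum too.
\end{proof}

\section{Relative commutants}

In \ref{implement}--\ref{alternative}, let $K=K_1\times\dots\times K_r\times S$, where
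the $K_i$ are simply connected simple groups and $S$ is a torus. Let $\alpha$ be a
cleft action of $K$ on an arbitrary factor $M$, with $N=M^K$ and $Z=N'\cap M$. The
algebra $Z^K$ is the centre of $N$, so it is central in $Z$.

\begin{lemma}\label{implement}
If $K_i$ acts trivially on the centre of $Z$, there is a continuous unitary
representation $u$ of $K_i$ in $Z$ with
$$\alpha_k(z)=u_kzu_k^*,\qquad\alpha_g(u_k)=u_{gkg^{-1}}
\qquad(k\in K_i,\ g\in K,\ z\in Z).$$
\end{lemma}

\begin{proof}
Disintegrate $Z$ and the action over $Z^K=L^\infty(Y)$ (for direct integrals see
\cite[IV.8]{Ta}). For almost every $y$, the action on $Z_y$ is ergodic and $K_i$ acts
trivially on the centre of $Z_y$. In particular, $Z$ is a finite algebra.

Every ergodic action is induced from an ergodic action of a closed subgroup on a
factor (\cite[Theorem 7]{Wa1}, see also \cite[Section 1]{NT}). Thus $Z_y$ consists of
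the bounded measurable functions $F:K\to P$ with $F(gl)=\alpha_l^{-1}F(g)$ for
$l\in L$, where $L$ acts ergodically on the factor $P$, and its centre is
$L^\infty(K/L)$. It follows that $K_i\subset L$, and so $K_i\subset[L^0,L^0]$. By
Theorem \ref{ergodic}, $K_i$ has finite spectrum on $P$. Now $k\in K_i$ acts on $Z_y$
by $(kF)(g)=\alpha_{g^{-1}kg}F(g)$, and conjugation by $g$ is an inner automorphism
of $K_i$. So $K_i$ has finite spectrum on $Z_y$ as well.

For each irreducible representation of $K_i$, the set of $y$ such that it occurs in
$Z_y$ is measurable. Hence there is a partition of unity $(q_n)$ in $Z^K$ such that
$K_i$ has finite spectrum on each $Zq_n$. On $Zq_n$ the derivations $\partial_X$,
$X\in\fk_i$, are bounded, and therefore inner by \cite{Sa}. Let $h_X$ be the
implementing element with vanishing centre-valued trace. By uniqueness,
$X\mapsto h_X$ is a $K$-equivariant Lie homomorphism into the skew-adjoint elements.
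Integrate it to $K_i$ and sum over $n$.
\end{proof}

It remains to pass from $Z$ to $M$. This is done by \ref{MU.prop}(3).

\begin{proposition}\label{dichotomy}
In the situation of Lemma \ref{implement}, either $K_i$ acts trivially on $Z$, or
$\alpha_k=\Ad u_k$ on all of $M$ for every $k\in K_i$.
\end{proposition}

\begin{proof}
Let $w$ be an eigenmatrix for a representation $\pi$ of $K$. Consider the two
representations
$$a_k=\beta_\pi(u_k),\qquad b_k=\pi(k)\ot u_k$$
of $K_i$ in $\End(V)\ot Z$. By \ref{MU.prop}(2), both implement $\alpha^\pi_k$ on
$\beta_\pi(Z)$. So $c_k=a_k^*b_k$ commutes with $\beta_\pi(Z)$. Hence $c$ is a
representation commuting with $a$, and $b$ is the restriction to the diagonal of the
representation $(k,l)\mapsto a_kc_l$ of $K_i\times K_i$.

Since $\alpha^\pi_g(b_k)=b_{gkg^{-1}}$, the isotypic projections of $b$ are fixed by
$\alpha^\pi$. By \ref{MU.prop}(3) they commute with $a$, and so also with $c$.
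Therefore every irreducible constituent $V_1\ot V_2$ of the representation of
$K_i\times K_i$ is isotypic for the diagonal. Its highest weight has multiplicity
one, so it is even irreducible for the diagonal. If $V_1$ and $V_2$ were both
nontrivial, then $\End(V_1)$ and $\End(V_2)$ would both contain the adjoint
representation, and $V_1\ot V_2$ would have a nonscalar intertwiner. So one of them
is trivial. With $p=\int u_k\,dk\in Z$, this says
$$\beta_\pi(1-p)\,(c_k-1)=0 .$$
Multiply on the left by $w^*$, and use $(\id\ot\alpha_k)(w^*)=w^*(\pi(k)\ot1)$. For
the automorphism $\gamma=\Ad u_k^*\circ\alpha_k$ of $M$ we obtain
\begin{equation}\label{gamma}
(1-p)\,(\gamma(x)-x)=0
\end{equation}
whenever $x$ is an entry of $w^*$. Now $\gamma$ fixes $N$, and $p$ commutes with $N$.
So, by \ref{cleft}, (\ref{gamma}) holds for all $x\in M$. It follows that
$$(1-p)\,x\,(\gamma(y)-y)=(1-p)\,(\gamma(xy)-xy)=0\qquad(x,y\in M).$$
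Since $M$ is a factor, either $p=1$ or $\gamma=\id$. In the first case $u$ is trivial.
\end{proof}

Let $\pi_i$ be the adjoint representation of $K$ on the complexification of $\fk_i$.

\begin{corollary}\label{alternative}
For each $i$, either the action of $K_i$ on $M$ is implemented by a continuous
unitary representation in $M$, or $\pi_i$ is neutral.
\end{corollary}

\begin{proof}
Let $L$ be the kernel of the action on the centre of $Z$. If $K_i\not\subset L$, then
$L\cap K_i$ is finite. As $K_i$ is connected, $L$ then commutes with $K_i$. So $\pi_i$
factors through $K/L$ and is neutral by Lemma \ref{Dedekind}.

If $K_i\subset L$, then by Proposition \ref{dichotomy} we may assume that $K_i$ acts
trivially on $Z$. By \ref{MU.prop}(2), $\beta_{\pi_i}(z)$ commutes with $\pi_i(K_i)$.
Schur's lemma gives $\beta_{\pi_i}(z)=1\ot\theta(z)$ for some map $\theta:Z\to Z$. Thus
$\beta_{\pi_i\ot\pi_i}(z)=1\ot\theta^2(z)$. But $\pi_i\ot\pi_i$ contains the trivial
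representation, through the Killing form, and $\pi_i$, through the bracket. By
naturality, $\theta^2=\id$ and $\theta^2=\theta$. So $\pi_i$ is neutral.
\end{proof}

\begin{theorem}\label{main}
Let a compact connected Lie group $K$ act on a factor $M$. Let $D$ be the subgroup
generated by the centre of $K$ and by those connected simple normal subgroups which
act by inner automorphisms. Then
\begin{zlist}
\item $(M^K)'\cap M=(M^D)'\cap M$;
\item every $g\in K$ for which $\alpha_g$ is inner lies in $D$;
\item the action of each connected simple normal subgroup contained in $D$ is
implemented by a continuous unitary representation of its universal cover in $M$.
\end{zlist}
\end{theorem}

\begin{proof}
We may replace $K$ by a finite cover $K_1\times\dots\times K_r\times S$. We may also
replace $M$ by $\wM$. For (1) this follows from (\ref{corner}). For (3), note that a
representation implementing $\alpha_k\ot\Ad\lambda_k$ has the form $u_k\ot\lambda_k$.
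So assume that the action is cleft.

If $\alpha_g=\Ad z$, then $\beta_{\pi_i}(z)=\pi_i(g)\ot z$ by \ref{MU.prop}(4). Thus
$\pi_i(g)=1$ whenever $\pi_i$ is neutral. In particular, $\pi_i$ is not neutral for
$K_i\subset D$, and (3) follows from Corollary \ref{alternative}. For
$K_i\not\subset D$, the same corollary shows that $\pi_i$ is neutral. These $\pi_i$ are
self-conjugate and their common kernel is $D$. This gives (2), and (1) follows from
\ref{neutral}.
\end{proof}

\section{Outer actions and Galois extensions}

For a closed subgroup $L\subset K$, write $Z_L=(\wM^L)'\cap\wM$. By \ref{cleft} and
\ref{MU}, this is an $\cO(L)$-module.

\begin{lemma}\label{steps}
Let $K$ act outerly on a factor $M$ and let $L$ be a closed subgroup. Assume that
\begin{rlist}
\item $Z_{L_0}=\C$ for some closed normal subgroup $L_0$ of finite index in $L$, or
\item $L$ is abelian and $\wM^L$ is a factor.
\end{rlist}
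Then $Z_L=\C$.
\end{lemma}

\begin{proof}
We first show that $Z_L$ is the closed span of $\cO(L)$-submodules $Y$ with
$YY^*+Y^*Y\subset\C$.

In case (i), take $Y=1_{gL_0}\act Z_L$ for the cosets $gL_0$. By (\ref{rule}), applied
to the representations of $L/L_0$, each $z\in Y$ satisfies $xz=z\alpha_g^{-1}(x)$ for
$x\in\wM^{L_0}$. Hence $YY^*+Y^*Y\subset Z_{L_0}$. In case (ii), take the spectral
subspaces of $L$ in $Z_L$. They are submodules by \ref{MU.prop}(2), and
$YY^*+Y^*Y$ lies in the centre of $\wM^L$.

A nonzero such $Y$ is spanned by a unitary $z$. So $f\act z=\varphi(f)z$ for a
character $\varphi$ of $\cO(L)$. Since each $\beta_\pi(z)$ is unitary, so are the
matrices $(\varphi(\pi_{ij}))$. Hence $\varphi$ is the evaluation at some $g\in L$. By
\ref{MU.prop}(4), $g$ acts as $\Ad z$. Therefore $g=e$ and $z\in\C$.
\end{proof}

\begin{thm}\label{minimal}{\bf Theorem (characterization of minimal actions).}
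Let a compact Lie group $K$ act on a factor $M$, and let $S$ be the identity component
of the centre of $K^0$. The following are equivalent:
\begin{blist}
\item the action is minimal;
\item the action is outer and $M^S$ is a factor;
\item $(\wM^K)'\cap\wM=\C$.
\end{blist}
In particular, if $K^0$ is semisimple, then every outer action of $K$ on a factor is
minimal.
\end{thm}

\begin{proof}
(a)$\Rightarrow$(b). The centre of $M^S$ lies in $(M^K)'\cap M$, and so does any unitary
implementing some $\alpha_g$.

(b)$\Rightarrow$(c). Since $M^S$ is a factor, $xM^Sy\neq0$ for any two nonzero
eigenvectors $x,y$ of $S$ in $M$. So the characters of $S$ occurring in $M$ form a
group, and by faithfulness all characters occur. Choose an orthonormal basis of $L^2K$
consisting of weight vectors for $S$, with rank one projections $p_a$. Then each
$p_a\wM^Sp_a\simeq M^S$ is a factor and each $p_a\wM^Sp_b$ is nonzero. Thus $\wM^S$ is
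a factor.

Lemma \ref{steps}(ii) gives $Z_S=\C$. By Lemma \ref{steps}(i), $Z_D=\C$ for the centre
$D$ of $K^0$. Theorem \ref{main}, applied to the outer action of $K^0$ on $\wM$, yields
$Z_{K^0}=Z_D=\C$. Using Lemma \ref{steps}(i) once more, we get $Z_K=\C$.

(c)$\Rightarrow$(a). By (\ref{corner}), $(M^K)'\cap M=\C$. If $\alpha_g=\id$, then
$1\ot\lambda_g\in Z_K$, and so $g=e$.
\end{proof}

Combining this with Theorem \ref{main}, we have the

\begin{corollary}\label{simple}
An action of a compact connected simple Lie group with trivial centre on a factor is
either minimal or implemented by a continuous projective representation.
\end{corollary}

We now return to the question posed in the introduction. Note that $M^\fin$ is an
$\cO(K)$-comodule algebra with coinvariants $M^K$.

\begin{thm}\label{Galois}{\bf Galois property of outer actions.}
Let a compact Lie group $K$ act outerly on a factor $M$. Assume that $K^0$ is semisimple
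or, more generally, that $M^S$ is a factor. Then $M^K\subset M^\fin$ is a faithfully flat
$\cO(K)$-Galois extension, and the comparison functor $-\ot_{M^K}M^\fin$ is an
equivalence from the right $M^K$-modules to the $(M^\fin,\cO(K))$-Hopf modules.
\end{thm}

\begin{proof}
Every $\cO(K)$-comodule is injective. By Schneider's theorem \cite[Theorem I]{Sc}, it
therefore suffices to show that the canonical map
$x\ot y\mapsto(g\mapsto x\alpha_g(y))$ is surjective.

Fix $\pi$ and consider $\mathcal F=(\End(V\oplus\C)\ot M)^K$. By \ref{cleft} this is a
corner of $\End(V\oplus\C)\ot\wM^K$, so it is a factor by Theorem \ref{minimal}(c). Let
$p,q\in\mathcal F$ be the projections onto $V$ and $\C$. Then $p\mathcal Fq$ is the space
of $\pi$-multiplets.

If $q$ is infinite, then $p\precsim q$. If $q$ is finite, then $M^K$ is a finite factor.
The normalised partial trace $E:p\mathcal Fp\to M^K$ is a conditional expectation with
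$E(x)\geq(\dim V)^{-2}x$ for $x\geq0$. A factor having such an expectation onto a finite
subfactor is finite (see \cite[1.1]{Po}), so $p$ is finite. In both cases there are
finitely many multiplets $v$ with $\sum_vvv^*=p$. Then
$$\sum_vv_i\,\alpha_g(v_j^*)=\pi_{ij}(g),$$
and the canonical map is surjective.
\end{proof}

\begin{thm}\label{examples}{\bf Examples.} \em
The following two actions on $R$ show the limits of Theorem \ref{minimal}.

(1) Take a weakly mixing automorphism of a diffuse probability space $Y$, and the dual
action of the circle on $L^\infty(Y)\rtimes\Z$. A unitary implementing an element of the
circle commutes with $L^\infty(Y)$. So it lies in $L^\infty(Y)$ and is an eigenfunction,
hence constant. Thus the action is outer, while its fixed algebra is $L^\infty(Y)$. The
condition on $S$ cannot be omitted.

(2) Let $G=(\Z/2)^2$ act on $M_2(\C)$ by the Pauli matrices, and let $K$ be the infinite
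iterated wreath product of $G$. It acts on the tree of words $v$ in the alphabet $G$, an
element $g$ having a label $g_v\in G$ at each vertex. Let $g$ act on
$\bigotimes_vM_2(\C)$ by applying $g_v$ to the factor at $v$ and moving it to $g(v)$. An
element $g\neq e$ moves infinitely many vertices, so it moves a central sequence and is
outer. On the first $n$ levels, the labels of level $n$ act ergodically on that level and
trivially on the earlier ones. By induction the action is ergodic. So $K$ cannot be
replaced by an arbitrary compact group.
\end{thm}

\section{Actions on the hyperfinite factor}

Two actions on $R$ are {\em conjugate} if an automorphism of $R$ intertwines them. Every
compact Lie group has an outer action on $R$ (Blattner \cite{Bl}), and any two minimal
actions of a compact group on $R$ are conjugate (Masuda and Tomatsu \cite{MT}). So Theorem
\ref{minimal} gives the

\begin{corollary}\label{unique}
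A compact Lie group with semisimple identity component has exactly one outer action on
$R$, up to conjugacy.
\end{corollary}

From now on $K$ is compact, connected and simply connected, and hence semisimple.

\begin{thm}\label{invariants}{\bf The invariants.} \em
For an action $\alpha$ of $K$ on a factor $M$, let $H$ be the group of those $g\in K$ for
which $\alpha_g$ is inner. By Theorem \ref{main}, there is a decomposition
$K=K'\times K''$ with $H=K'\times F$, where $F$ is a subgroup of the finite centre of
$K''$. Moreover, $K'$ is implemented by a continuous representation $u$. This
representation is unique, since $K'$ has no nontrivial characters, and so it is
$K$-equivariant.

A unitary implementing an element of $F$ is multiplied by a character of $K$ under
$\alpha$, and is therefore fixed. Hence these unitaries commute with each other and with
$u(K')$. An abelian extension of $F$ by the circle splits. So $u$ extends to a continuous
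representation of $H$ with
$$\alpha_h=\Ad u_h,\qquad\alpha_g(u_h)=u_{ghg^{-1}}\qquad(h\in H,\ g\in K),$$
which is unique up to a character of $H$.

Let $\widehat H$ be the set of classes of irreducible representations of $H$, and let
$p_\rho$, $\rho\in\widehat H$, be the isotypic projections of $u$. If $M=R$, with trace
$\tau$, then
$$\mu(\rho)=\tau(p_\rho)$$
is a probability measure on $\widehat H$. Its class $[\mu]$ modulo translation by the
characters of $H$ depends only on $\alpha$. This is the analogue of the inner invariant of
\cite{Jo}.
\end{thm}

\begin{lemma}\label{fixed}
The $p_\rho$ are central in $M^K$, and each nonzero $M^Kp_\rho$ is a factor. If $M$ is of
type ${\rm II}$, then $M^K$ has no minimal projections.
\end{lemma}

\begin{proof}
The $p_\rho$ are fixed by $K$, and $u$ commutes with $M^K$. We have
$p_\rho Mp_\rho=\End(V_\rho)\ot M_\rho$ with the factor $M_\rho=M^Hp_\rho$. The group $K''$
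acts trivially on $\End(V_\rho)$. If $g\in K''$ is inner on $M_\rho$, then it is inner on
$p_\rho Mp_\rho$, hence on $M$, and so $g\in F$. Thus $K''/F$ acts outerly on $M_\rho$.

By Theorem \ref{minimal}, the fixed algebra $M^Kp_\rho$ has trivial relative commutant in
$M_\rho$. In particular, it is a factor. By (\ref{corner}), a minimal projection in it would
be minimal in $M_\rho$.
\end{proof}

\begin{theorem}\label{classification}
Let $K$ be a compact connected simply connected Lie group. The assignment
$$\alpha\longmapsto(H,[\mu])$$
is a bijection between
\begin{rlist}
\item the conjugacy classes of actions of $K$ on the hyperfinite ${\rm II}_1$ factor, and
\item the pairs consisting of a closed normal subgroup $H\subset K$ and a probability measure
on $\widehat H$, taken modulo translation by the characters of $H$.
\end{rlist}
\end{theorem}

\begin{proof}
Let $\fH=L^2K\ot\ell^2$, and write $\lambda$ also for the representation $\lambda\ot1$ on it.
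On tensor products of $R$ with copies of $B(\fH)$ we use the product trace $\Tr$. It is
semifinite on the fixed algebras below, because $\fH$ is a sum of finite dimensional
representations.
\smallskip

{\em Existence.} Fix $H$ and an outer action $\gamma$ of $K/H$ on $R$. Let $K$ act on
$\mathcal R=R\,\overline\ot\,B(\fH)$ by $\gamma\ot\Ad\lambda$. The inner elements are those of
$H$, and they are implemented by $1\ot\lambda_h$. Every isotypic projection $p_\rho$ has
infinite trace. By Lemma \ref{fixed}, for any probability measure $\mu$ on $\widehat H$ there
is a projection $p_\mu\in\mathcal R^K$ with
$$\Tr(p_\mu p_\rho)=\mu(\rho)\quad\text{for all }\rho\in\widehat H .$$
The corner $p_\mu\mathcal Rp_\mu$ is isomorphic to $R$, and the action on it has the
invariants $(H,[\mu])$.
\smallskip

{\em Uniqueness.} Let $\alpha$ be any action on $R$ with these invariants, and choose $u$ so
that it yields the measure $\mu$. We show that $\alpha$ is conjugate to the action on
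$p_\mu\mathcal Rp_\mu$.

Let $K$ act on $\mathcal M=R\,\overline\ot\,B(\fH)$ by $\alpha\ot\Ad\lambda$. The projection
onto the fixed vectors of the representation $u\ot\lambda$ of $H$ is nonzero, and so it has
infinite trace. By Lemma \ref{fixed}, it dominates a projection $f\in\mathcal M^K$ with
$\Tr(f)=1$. The group $H$ acts trivially on $f\mathcal Mf\simeq R$, and $K/H$ acts outerly.
By Corollary \ref{unique}, this action is conjugate to $\gamma$.

Now let $K$ act on $\mathcal L=\mathcal M\,\overline\ot\,B(\fH)$ by
$\alpha\ot\Ad\lambda\ot\Ad\lambda$. Here $H$ is implemented by $u\ot\lambda\ot\lambda$, with
isotypic projections $P_\rho$. The corner of $\mathcal L$ cut out by $f\ot1$ is equivariantly
isomorphic to $\mathcal R$, by an isomorphism which preserves the trace and the representation
of $H$. So we may regard $p_\mu$ as a projection in $\mathcal L^K$.

On the other hand, let $p_0\in B(\fH)$ be the projection onto a line of $K$-fixed vectors. Then
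$p=1\ot p_0\ot p_0\in\mathcal L^K$ cuts out the given action $\alpha$. We have
$$\Tr(pP_\rho)=\mu(\rho)=\Tr(p_\mu P_\rho)\quad\text{for all }\rho\in\widehat H .$$
By Lemma \ref{fixed}, each $\mathcal L^KP_\rho$ is a factor. Hence $p$ and $p_\mu$ are
equivalent in $\mathcal L^K$, and a partial isometry between them conjugates the two actions.
\end{proof}

\begin{thm}{\bf Semisimple groups in general.} \em
Any compact connected semisimple Lie group has the form $K/C$, with $K$ as above and $C$ a
finite central subgroup. Its actions are the actions of $K$ for which $C\subset H$ and $u|_C$
is scalar. Thus they correspond to the pairs $(H,[\mu])$ such that $C\subset H$ and $C$ acts by
one and the same character in all representations in the support of $\mu$.

If $K/C$ is simple with trivial centre, then either $H=K$ or $H=C$. The first case gives the
inner actions. The second gives a single further action, the minimal one.
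\end{thm}

\end{document}
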